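\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title[Almost uniform ergodic theorems and property (T)]{Almost uniform ergodic theorems below $L_2$ and Kazhdan's property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a locally compact second countable group $G$ act by trace-preserving automorphisms on a finite von Neumann algebra. We determine the integrability needed for an ergodic theorem with almost uniform convergence. If $G$ has property (T), there are averages on $G$ that converge almost uniformly on all of $L_1$. If it does not, no sequence of averages achieves this on any Orlicz class that is not contained in $L_2$. For semisimple Lie groups with property (T) we treat the ball averages themselves. In every ergodic action they are of weak type $(1,1)$ and converge bilaterally almost uniformly on $L_1$. The convergence is almost uniform on $L_1$ along integer radii, and on $L\log L$ along real radii. The proof combines a random walk on the Iwasawa subgroup with a filling scheme carried out on square roots of operators.
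\end{abstract}
\maketitle

\section{Introduction}
The ergodic theorems of Birkhoff and Wiener hold for every integrable function, and so does Lindenstrauss's theorem for amenable groups \cite{Lin}. Each rests on a maximal inequality of weak type $(1,1)$. If one does not insist on geometric averages, every locally compact second countable group has such a theorem: the Ces\`aro means of the convolution powers of a probability measure converge almost everywhere on $L_1$.

Geometric averages on non-amenable groups are more delicate. For balls in semisimple Lie groups, Nevo, Stein and Margulis proved pointwise ergodic theorems in $L_p$ for $p>1$ \cite{Ne,NS,MNS}. Bowen and Nevo reached $L\log L$ in real rank one \cite{BN}. The weak type $(1,1)$ inequality holds on the symmetric space \cite{Str} and on the free group \cite{NT}, but it does not transfer to actions. Indeed, the $L_1$ ergodic theorem fails for free groups \cite{Tao} and for $\mathrm{PSL}_2(\mathbb R)$ \cite{BB}.

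In a von Neumann algebra the mode of convergence is itself in question. Lance \cite{La} proved the first individual ergodic theorem, with \emph{almost uniform} (a.u.) convergence for bounded elements. Yeadon \cite{Ye} reached $L_1$ with the weaker \emph{bilaterally almost uniform} (b.a.u.) convergence, and Junge and Xu \cite{JX} proved the maximal inequalities in $L_p$. Yeadon's inequality, combined with Kadison's, gives a.u.\ convergence of ergodic averages on $L_2$. Hong and Ricard \cite{HRi} showed that it can fail on $L_p$ for every $p<2$.

Noncommutative ergodic theorems are now known for free groups \cite{AD,Hu} and for amenable groups \cite{HLW,CW}. Hong and Ray \cite{HR} treated spherical averages on $SO^0(n,1)$, and ball averages on semisimple groups with a spectral gap, in $L_p$ with $p>1$. Near $L_1$ the noncommutative theory can be worse than the classical one: Rota's theorem, a standard tool for free groups, fails in $L(\log L)^\alpha$ for $1\le\alpha<2$ \cite{GMR}. Two questions remain. Which groups have an ergodic theorem in Lance's form below $L_2$? Do ball averages satisfy a noncommutative ergodic theorem on $L_1$?

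Our first result settles the first question. Unexplained notation is defined in Section~\ref{prelim}.

\begin{thm}[Dichotomy for almost uniform convergence]\label{thmA}
Let $G$ be a locally compact second countable group.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $G$ has property (T), and let $\mu$ be a probability measure on $G$ with a strictly positive continuous density. Let $(\M,\tau,G,\pi)$ be any $W^*$-dynamical system with $\tau(1)=1$, and let $E$ be the conditional expectation onto the fixed points. Then $\pi(\mu^{*n})x\to Ex$ a.u.\ for every $x\in L_1(\M)$.
\item Suppose that $G$ does not have property (T). Then $G$ has an ergodic action on the hyperfinite $\mathrm{II}_1$ factor $\M$ with the following property. Let $(\mu_n)$ be any sequence of probability measures on $G$. Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(0)=0$ and $\liminf_{t\to\infty}\Phi(t)/t^2=0$. Then there is $x\in L_1(\M)_+$ with $\tau(\Phi(x))<\infty$ such that $\pi(\mu_n)x$ does not converge a.u.\ to $\tau(x)1$.
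\end{enumerate}
\end{thm}

For every $G$, the Ces\`aro means of $\pi(\mu)$ converge a.u.\ on $L_2$. So the largest Orlicz class on which $G$ has an a.u.\ ergodic theorem is $L_1$ if $G$ has property (T), and $L_2$ otherwise. The dichotomy has no commutative counterpart, since there every group reaches $L_1$.

Our second result concerns the ball averages $\beta_t$. We say that an action has a spectral gap if it satisfies the decay estimate of Definition~\ref{gapdef}. There are two cases: either $\tau(1)=1$ and $Ex=\tau(x)1$, or $E=0$. The first covers every ergodic action of a semisimple group with property (T). The second covers operator-valued functions on any symmetric space of noncompact type.

\begin{thm}[Ball averages at the endpoint]\label{thmB}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, and let $(\M,\tau,G,\pi)$ have a spectral gap. There is a constant $C$ such that the following hold.
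\begin{enumerate}[label=\textup{(\roman*)}]
\item For $x\in L_1(\M)_+$ and $\lambda> C\|Ex\|_\infty$,
\[
\sum_{n\ge1}\tau\big(\chi_{(\lambda,\infty)}(\pi(\beta_n)x)\big)\le C\frac{\|x\|_1}{\lambda}.
\]
\item The family $(\pi(\beta_t))_{t\ge1}$ is of weak type $(1,1)$, and $\pi(\beta_t)x\to Ex$ b.a.u.\ as $t\to\infty$ for every $x\in L_1(\M)$.
\item If $t_1\ge1$ and $t_{n+1}\ge t_n+1$ for all $n$, then $\pi(\beta_{t_n})x\to Ex$ a.u.\ for every $x\in L_1(\M)$.
\item If $x\in L_1(\M)$ and $\tau(|x|\log^+|x|)<\infty$, then $\pi(\beta_t)x\to Ex$ a.u.\ as $t\to\infty$.
\end{enumerate}
\end{thm}

\begin{cor}\label{corC}
For $G$ as in Theorem~\ref{thmB} the following are equivalent. In (b) and (c) the actions range over all ergodic actions with $\tau(1)=1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ has property (T).
\item $\pi(\beta_n)x\to\tau(x)1$ a.u.\ for all actions and all $x\in L_1(\M)$.
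\item For some $p<2$, $\pi(\beta_n)x\to\tau(x)1$ a.u.\ for all actions and all $x\in L_p(\M)$.
\end{enumerate}
\end{cor}

Part (ii) of Theorem~\ref{thmB} includes the operator-valued form of Str\"omberg's inequality \cite{Str} for radii $t\ge1$. Parts (iii) and (iv) cannot be merged: Proposition~\ref{example} gives an integrable operator-valued function on $G/K$ whose ball averages do not converge a.u.\ along real radii. That example has infinite trace, and we do not determine the optimal class in (iv).

Several ingredients come from earlier work. Theorem~\ref{thmA}(i) uses the filling scheme of Chacon and Ornstein \cite{CO}. Theorem~\ref{thmA}(ii) places the matrix martingale of Hong and Ricard \cite{HRi} inside an action of Connes--Weiss type \cite{CoW}. Representing spheres by a Markov chain goes back to Bufetov \cite{Bu}, and comparing balls with horospherical averages appears in \cite{Str,BN}.

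The main difficulty lies in Theorem~\ref{thmB}. Balls are not convolution powers. They are dominated by the laws of a process that carries hidden information, and a filling scheme must remove mass from this process according to its averaged density. For operators, such a removal need not leave positive pieces. We therefore cut the square root of $x$, in the spirit of Cuculescu's construction \cite{Cu}. The removed pieces then interfere with one another. We control the interference by separating old pieces from recent ones, at a depth determined by the trace of the level set being estimated.

The paper is organized as follows. Section~\ref{prelim} collects preliminaries. Sections~\ref{secT} and~\ref{secfail} prove the two parts of Theorem~\ref{thmA}. Section~\ref{secdisp} proves a weak type inequality for a general class of averages. Section~\ref{secball} applies it to semisimple groups, and Section~\ref{secreal} gives the example with real radii.

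\section{Preliminaries}\label{prelim}

\subsection{Noncommutative $L_p$-spaces}
Throughout, $\M$ is a von Neumann algebra with separable predual and a normal semifinite faithful trace $\tau$. We write $L_p(\M)$ for the associated spaces, $s(x)$ for the support of $x\ge0$, and $e^\perp=1-e$ for a projection $e$. For a positive $\tau$-measurable operator $x$ and $\lambda\ge0$, put $d(x;\lambda)=\tau(\chi_{(\lambda,\infty)}(x))$. This quantity is monotone in $x$, and by \cite{FK}
\begin{equation}\label{dist}
d(x+y;\lambda+\lambda')\le d(x;\lambda)+d(y;\lambda'),\qquad \lambda^p\,d(x;\lambda)\le\|x\|_p^p .
\end{equation}

\begin{thm}[Cuculescu \cite{Cu}]\label{cuc}
Let $E_1,\dots,E_n$ be trace-preserving conditional expectations onto increasing subalgebras of $\M$. For $b\in L_1(\M)_+$ and $\lambda>0$ there is a projection $q$ with $\tau(q^\perp)\le\tau(b)/\lambda$ and $qE_j(b)q\le\lambda$ for all $j$.
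\end{thm}

\subsection{Pointwise convergence}
A family $x_t$ converges to $x$ a.u.\ if for every $\varepsilon>0$ there is a projection $e$ with $\tau(e^\perp)<\varepsilon$ and $\|(x_t-x)e\|_\infty\to0$. It converges b.a.u.\ if the same holds with $e(x_t-x)e$. Positive maps $S_t$ are of weak type $(1,1)$ if for all $x\in L_1(\M)_+$ and $\lambda>0$ there is a projection $e$ with $\tau(e^\perp)\le C\|x\|_1/\lambda$ and $e(S_tx)e\le\lambda$ for all $t$.

For any sequence $(x_n)$, the projection $e=\bigwedge_n\chi_{[0,\lambda_n]}(|x_n|)$ satisfies
\begin{equation}\label{meet}
\|x_ne\|_\infty\le\lambda_n,\qquad \tau(e^\perp)\le\sum_nd(|x_n|;\lambda_n).
\end{equation}
In particular, $\sum_n\|x_n\|_2^2<\infty$ implies $x_n\to0$ a.u. We use the Banach principle in the following form.

\begin{lem}\label{banach}
Let $S_t$ and $S$ be bounded maps on $L_1(\M)$ such that $S_ty\to Sy$ a.u.\ for all $y\in L_1(\M)\cap\M$. Let $x\in L_1(\M)_+$ and put $x^{(l)}=x\chi_{(l,\infty)}(x)$. Suppose that for all $\varepsilon,\lambda>0$ and all sufficiently large $l$ there is a projection $e$ with $\tau(e^\perp)\le\varepsilon$ and $\sup_t\|(S_tx^{(l)})e\|_\infty\le\lambda$. Then $S_tx\to Sx$ a.u. The same holds with bilateral bounds and b.a.u.\ convergence.
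\end{lem}
\begin{proof}
For each $i\ge1$ choose a large $l$ and three projections whose complements have trace at most $\varepsilon2^{-i}$. The first bounds all $S_tx^{(l)}$ by $1/i$. The second bounds $Sx^{(l)}$ by $1/i$, which is possible since $\|x^{(l)}\|_1\to0$. On the third, $(S_t-S)(x-x^{(l)})\to0$ in norm. The meet $e$ of all these projections has $\tau(e^\perp)\le3\varepsilon$, and $\limsup_t\|(S_tx-Sx)e\|_\infty\le2/i$ for every $i$.
\end{proof}

\subsection{Noncommutative dynamical systems}
A $W^*$-dynamical system $(\M,\tau,G,\pi)$ is a $\sigma$-weakly continuous action of $G$ on $\M$ by $\tau$-preserving $*$-automorphisms. It extends to a strongly continuous isometric action on $L_p(\M)$ for $1\le p<\infty$. For a finite measure $\mu$ on $G$ we write $\pi(\mu)x=\int\pi(g)x\,d\mu(g)$, and $\|\mu\|$ denotes the total variation. The action is ergodic if its fixed points are the scalars.

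The group $G$ has property (T) if every unitary representation with almost invariant vectors has a nonzero invariant vector. We need two facts.
\begin{itemize}
\item If a representation $\varrho$ has no almost invariant vectors and the probability measure $\mu$ has a strictly positive continuous density, then $\|\varrho(\mu)\|<1$ \cite[Appendix G.4]{BHV}.
\item If $G$ does not have property (T), it has a unitary representation on a separable Hilbert space with almost invariant vectors and no nonzero finite-dimensional subrepresentation \cite{BV}.
\end{itemize}

\section{Ergodic theorem for groups with property (T)}\label{secT}

\subsection{A one-sided inequality for increasing families}
An inequality $0\le F\le y$ controls $eFe$ but not $Fe$. For increasing families one can control $Fe$ as well.

\begin{lem}\label{mono}
Let $(F_t)$ be an increasing family in $L_1(\M)_+$, indexed by a totally ordered set, with $F_t\le y\in L_1(\M)$. For every $\lambda>0$ there is a projection $e$ with
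\[
\tau(e^\perp)\le 4\,\tau\big((y-\lambda)_+\big)/\lambda,\qquad \sup_t\|F_te\|_\infty\le4\lambda .
\]
\end{lem}
\begin{proof}
Put $\gamma=\tau((y-\lambda)_+)/\lambda$. First consider a finite chain $0=F_0\le F_1\le\dots\le F_n=y$. Work in $M_n\otimes\M$ with the trace $\mathrm{Tr}\otimes\tau$, and identify $\M$ with the corner $e_{11}\otimes\M$. Let
\[
a=\sum_je_{j1}\otimes(F_j-F_{j-1})^{1/2},\qquad b=aa^*,\qquad P_j=\sum_{i\le j}e_{ii}\otimes 1.
\]
Then $F_j=a^*P_ja$ and $F_j^2=a^*P_jbP_ja$. Since $a^*a=y$, the operator $b'=(b-\lambda)_+$ has trace $\lambda\gamma$.

The maps $E_jz=P_jzP_j+\sum_{i>j}e_{ii}ze_{ii}$ are conditional expectations onto increasing subalgebras, and $P_jbP_j\le\lambda+E_jb'$. By Theorem~\ref{cuc} there is a projection $q$, with $q^\perp$ of trace at most $\gamma$, such that $qP_jbP_jq\le2\lambda$ for all $j$. The right support $f\in\M$ of $q^\perp a$ is equivalent to a subprojection of $q^\perp$, so $\tau(f)\le\gamma$. Set $e=f^\perp\wedge\chi_{[0,2\lambda]}(y)$. Then $\tau(e^\perp)\le2\gamma$ and $ae=qae$. Hence
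\[
eF_j^2e=(ae)^*\,qP_jbP_jq\,(ae)\le2\lambda\, eye\le4\lambda^2 .
\]

In general, this gives a projection $e_J$ for each finite set $J$ of indices. A weak$^*$ cluster point $h$ of the net $(e_J)$ satisfies $0\le h\le1$, $\tau(1-h)\le2\gamma$ and $\|F_th\|_\infty\le2\lambda$ for all $t$. Take $e=\chi_{[1/2,1]}(h)$. Then $e^\perp\le2(1-h)$, and $e=hh'$ with $\|h'\|_\infty\le2$.
\end{proof}

\subsection{Positive maps with a spectral gap}
\begin{prop}\label{markov}
Let $\tau(1)=1$ and let $T$ be a positive, unital, trace-preserving map on $\M$. Let $E$ be a trace-preserving conditional expectation with $TE=ET=E$ and $\|T-E\|_{2\to2}\le q<1$. For $x\in L_1(\M)_+$ and $\lambda>0$ there is a projection $e$ with
\[
\tau(e^\perp)\le\big(5+(1-q)^{-2}\big)\frac{\|x\|_1}{\lambda},\qquad\sup_{k\ge0}\|(T^kx)e\|_\infty\le5\lambda .
\]
Moreover $T^kx\to Ex$ a.u.\ for every $x\in L_1(\M)$.
\end{prop}
\begin{proof}
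Put $z_0=x$, and recursively $r_k=\min(z_k,\lambda)$, $b_k=z_k-r_k$ and $z_{k+1}=Tb_k$. Then $\tau(z_{k+1})=\tau(z_k)-\tau(r_k)$, so $\sum_k\tau(r_k)\le\|x\|_1$. By induction,
\[
T^kx=b_k+h_k+y_k,\qquad h_k=\sum_{j\le k}(T^{k-j}-E)r_j,\qquad y_k=\sum_{j\le k}Er_j .
\]
Since $r_k=\lambda$ on $s(b_k)$, we have $\sum_k\tau(s(b_k))\le\|x\|_1/\lambda$. Since $\|T^m-E\|_{2\to2}\le q^m$, Young's inequality gives
\[
\sum_k\|h_k\|_2^2\le(1-q)^{-2}\sum_j\|r_j\|_2^2\le(1-q)^{-2}\lambda\|x\|_1 .
\]
Finally, $y_k$ increases to an element of trace at most $\|x\|_1$. Let $e$ be the meet of all $s(b_k)^\perp$, all $\chi_{[0,\lambda]}(|h_k|)$, and the projection given by Lemma~\ref{mono} for $(y_k)$. It has the stated properties.

For bounded $y$ we have $\sum_k\|T^ky-Ey\|_2^2<\infty$. So the last assertion follows from Lemma~\ref{banach} and linearity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(i)]
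The representation of $G$ on $(1-E)L_2(\M)$ has no nonzero invariant vectors. By property (T) it has no almost invariant vectors. Hence $\|\pi(\mu)-E\|_{2\to2}<1$, and Proposition~\ref{markov} applies to $T=\pi(\mu)$.
\end{proof}

\section{Failure of almost uniform convergence without property (T)}\label{secfail}

\subsection{The action}
Suppose that $G$ does not have property (T). Take a unitary representation with almost invariant vectors and no nonzero finite-dimensional subrepresentation. Let $H_0$ be its underlying real Hilbert space, and put $H=H_0\oplus H_0$.

Let $\M_0$ be the tracial von Neumann algebra generated by the Clifford algebra of $H$. Its generators $c(\xi)$ are self-adjoint, linear in $\xi\in H$, and satisfy $c(\xi)^2=\|\xi\|^2$. The group acts by $\pi(g)c(\xi)=c(g\xi)$. Let $\M$ be the infinite tensor power of $\M_0$ with the diagonal action. It is the hyperfinite $\mathrm{II}_1$ factor. The space $L_2(\M)\ominus\mathbb C1$ is a direct sum of subrepresentations of tensor powers $H_{\mathbb C}^{\otimes k}$, $k\ge1$. These have no nonzero invariant vectors, because $H_{\mathbb C}$ has no nonzero finite-dimensional subrepresentation. So the action is ergodic.

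Fix $(\mu_n)$ and $\Phi$ as in Theorem~\ref{thmA}(ii). For bounded sequences, a.u.\ convergence implies convergence in $L_2$. We may therefore assume that
\begin{equation}\label{mean}
\|\pi(\mu_n)y-\tau(y)1\|_2\to0\qquad\text{for all }y\in\M ,
\end{equation}
since otherwise some positive bounded element already has the required property.

Call $y$ \emph{$(n,\delta)$-invariant} if $\int\|\pi(g)y-y\|_\infty\,d\mu_i(g)\le\delta$ for all $i\le n$. Unit vectors $\xi,\xi'$ in the two summands of $H$ give anticommuting symmetries $c(\xi),c(\xi')$ of trace zero, which generate a copy of $M_2$. Moreover $\|\pi(g)c(\xi)-c(\xi)\|_\infty=\|g\xi-\xi\|$, and each $\mu_i$ is tight. So for all $n$ and $\delta$, every tensor factor contains an $(n,\delta)$-invariant symmetry of trace zero. Likewise, any $s$ factors together contain a unital copy of $M_{2^s}$ with $(n,\delta)$-invariant matrix units.

\subsection{Simulating a matrix martingale}
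\begin{lem}\label{block}
Let $N=2^s$, $\delta>0$ and $n_0\ge1$. There are integers $n_0<n_1<\dots<n_N$, symmetries $\epsilon_1,\dots,\epsilon_N$ and $N\times N$ matrix units $e_{ij}$ with the following properties. The symmetries and the matrix algebra lie in disjoint finite sets of tensor factors, which can be chosen to avoid any given finite set. The operators
\[
X=\sum_{i,j}\epsilon_i\epsilon_je_{ij},\qquad Y_k=\sum_{i,j>k}\epsilon_i\epsilon_je_{ij}+\sum_{i\le k}e_{ii}
\]
satisfy $\|\pi(\mu_n)X-X\|_2\le\delta$ for $n\le n_0$, and $\|\pi(\mu_{n_k})X-Y_k\|_2\le\delta$ for $0\le k\le N$.
\end{lem}
\begin{proof}
Let $\delta'=\delta/(3N^2)$. For $k=1,\dots,N$, first choose an $(n_{k-1},\delta')$-invariant symmetry $\epsilon_k$ of trace zero in a new factor. Then use \eqref{mean} to choose $n_k>n_{k-1}$ such that $\|\pi(\mu_{n_k})y\|_2\le\delta'$ for $y=\epsilon_i$ and $y=\epsilon_i\epsilon_j$, whenever $i,j\le k$ and $i\ne j$. Finally choose $(n_N,\delta')$-invariant matrix units in $s$ new factors.

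If $y,y'$ are contractions and $y'$ is $(n,\delta')$-invariant, then $\pi(\mu_n)(yy')$ is within $\delta'$ of $(\pi(\mu_n)y)y'$. In each term of $\pi(\mu_{n_k})X$, use this to pull out $e_{ij}$ and the symmetries of index greater than $k$. If $i=j$ or $i,j>k$, what remains is $1$. Otherwise it has $L_2$-norm at most $\delta'$. So each of the $N^2$ terms is within $3\delta'$ of the corresponding term of $Y_k$. For $n\le n_0$ all three factors can be pulled out.
\end{proof}

Conjugating by the unitary $\sum_i\epsilon_ie_{ii}$ shows that $X=NP$, where $P$ is a projection of trace $1/N$. Put $W_k=\sum_{j>k}\epsilon_k\epsilon_je_{jk}$. Then $Y_{k-1}-Y_k=W_k+W_k^*$, $W_k^2=0$ and $W_k^*W_k=(N-k)e_{kk}$. Hence
\begin{equation}\label{W}
W_k^*(Y_{k-1}-Y_k)=(N-k)e_{kk},\qquad\|W_k\|_2\le1,\qquad\|W_k\|_\infty\le\sqrt N .
\end{equation}

\subsection{Proof of Theorem~\ref{thmA}(ii)}
We choose powers of two $N_l$ such that, with $t_l=l\sqrt{N_l}$,
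\[
N_l\ge l^24^l,\qquad N_{l+1}\ge4N_l,\qquad\Phi(2t_l)\le2^{-l}N_l .
\]
To do so, take a large $t$ with $\Phi(t)\le2^{-l}t^2/(8l^2)$, and let $N_l$ be the largest power of two with $2l\sqrt{N_l}\le t$. Put $\theta_l=l/\sqrt{N_l}\le2^{-l}$ and $\delta_l=2^{-l-3}/\sqrt{N_l}$.

Apply Lemma~\ref{block} successively with $N=N_l$ and $\delta=\delta_l$, always in new factors, to obtain $X_l=N_lP_l$. At stage $l$, take $n_0$ larger than all earlier times. By \eqref{mean} we can also take it so large that $\pi(\mu_n)\sum_{l'<l}\theta_{l'}X_{l'}$ is within $\delta_l$ of its limit in $L_2$ for all $n\ge n_0$. Define
\[
x=\sum_l\theta_lX_l=\sum_lt_lP_l .
\]
Then $\tau(x)=\sum\theta_l<\infty$. The projections $P_l$ commute and $t_{l+1}\ge2t_l$. So $x\le2t_l$ on the part where $P_l$ is the last projection equal to $1$, and therefore $\tau(\Phi(x))\le\sum_l\Phi(2t_l)/N_l<\infty$.

Suppose that $a_n=\pi(\mu_n)x$ converges a.u. Then there is a projection $e\ne0$ with $\|(a_n-a_{n'})e\|_\infty\le1$ for all large $n,n'$. Consider a large stage $l$, and write $N=N_l$. For $1\le k\le N$,
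\[
\big\|a_{n_{k-1}}-a_{n_k}-\theta_l(Y_{k-1}-Y_k)\big\|_2\le2\delta_l+2\delta_l+2\sum_{l'>l}\delta_{l'}\le N^{-1/2}.
\]
The three terms come from the earlier stages, from stage $l$, and from the later stages. Multiply by $W_k^*$ on the left and by $e$ on the right. By \eqref{W} we get $\theta_l(N-k)\|e_{kk}e\|_2\le2$.

Fix $0<\alpha<1$. For $k\le(1-\alpha)N$ this gives $\tau(e_{kk}e)\le4/(l^2\alpha^2N)$. For the remaining $k$ we use $\tau(e_{kk}e)\le1/N$. Summing over $k$,
\[
\tau(e)\le\frac4{l^2\alpha^2}+\alpha+\frac1{N_l}.
\]
Letting $l\to\infty$ and then $\alpha\to0$ gives $e=0$, a contradiction. \qed

\section{A weak type inequality for dispersive sequences}\label{secdisp}
From now on $Ex=\kappa\tau(x)1$, where either $\kappa=1$ and $\tau(1)=1$, or $\kappa=0$.

\begin{defn}\label{disp}
Let $B\ge1$ and $0<q<1$. A sequence $(\mu_k)_{k\ge0}$ of probability measures on $G$ is \emph{dispersive} for $\pi$, with constants $B$ and $q$, if there are random elements $\gamma_k\in G$ with laws $\mu_k$, adapted to a filtration $(\mathcal F_k)$, and positive measures $\eta_m$ on $G$ for $m\ge1$, such that:
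\begin{enumerate}[label=(\alph*)]
\item the conditional law of $\gamma_{k+m}\gamma_k^{-1}$ given $\mathcal F_k$ is almost surely at most $\eta_m$;
\item $\|\eta_m\|\le B$ and $\big\|\pi(\eta_m)-\|\eta_m\|E\big\|_{2\to2}\le Bq^m$.
\end{enumerate}
\end{defn}

Let $\eta_0$ be the point mass at the identity. For $m\ge0$ and $f,y\in L_2(\M)_+$ we then have
\begin{equation}\label{mix}
\tau\big(f\,\pi(\eta_m)y\big)\le B\kappa\,\tau(f)\tau(y)+Bq^m\|f\|_2\|y\|_2 ,
\end{equation}
where the first term is absent if $\kappa=0$.

\begin{thm}\label{count}
Let $(\mu_k)$ be dispersive for $\pi$. There is $A=A(B,q)$ such that, for all $x\in L_1(\M)_+$ and all $\lambda>0$ with $\lambda\ge\kappa\|x\|_1$,
\[
\sum_{k\ge0}d\big(\pi(\mu_k)x;A\lambda\big)\le A\frac{\|x\|_1}{\lambda}.
\]
\end{thm}
\begin{proof}
Let $\Omega$ be the underlying probability space. For $v$ in the Hilbert space $L_2(\Omega;L_2(\M))$ put
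\[
[v]_k=\EE\,\pi(\gamma_k)(v^*v)\in L_1(\M)_+ .
\]
Then $\tau([v]_k)=\|v\|^2$ and $[v+w]_k\le2[v]_k+2[w]_k$. For $f\in\M_+$, the map $v\mapsto\tau(f[v]_k)^{1/2}$ is a seminorm. Taking the supremum over such $f$ with $\|f\|_2\le1$ shows that $v\mapsto\|[v]_k\|_2^{1/2}$ satisfies the triangle inequality. If $v$ is $\mathcal F_j$-measurable and $k\ge j$, conditioning on $\mathcal F_j$ and using (a) gives
\begin{equation}\label{transport}
[v]_k\le\pi(\eta_{k-j})[v]_j .
\end{equation}

\emph{Step 1: cutting the square root.} Let $c(s)=(1-\lambda/s)_+^{1/2}$, with $c(0)=0$. Starting from $v_{-1}=x^{1/2}$, define for $k\ge0$
\[
z_k=[v_{k-1}]_k,\qquad v_k=v_{k-1}\cdot\pi(\gamma_k^{-1})\big(c(z_k)\big),\qquad w_k=v_{k-1}-v_k .
\]
The operator $z_k$ is not random, and $v_k,w_k$ are $\mathcal F_k$-measurable. Directly from the definition,
\begin{align*}
[v_k]_k&=c(z_k)^2z_k=(z_k-\lambda)_+,\\
r_k:=[w_k]_k&=(1-c(z_k))^2z_k\le\min(z_k,\lambda).
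\end{align*}
Put $\varepsilon_k=\tau(\min(z_k,\lambda))/\lambda$. Then $\|v_{k-1}\|^2-\|v_k\|^2=\lambda\varepsilon_k$. Therefore
\begin{equation}\label{eps}
\sum_k\varepsilon_k\le\frac{\|x\|_1}{\lambda},\quad \tau\big(s([v_k]_k)\big)\le\varepsilon_k,\quad\tau(r_k)\le\lambda\varepsilon_k,\quad\|r_k\|_2\le\lambda\varepsilon_k^{1/2}.
\end{equation}
Let $u_k=x^{1/2}-v_k=\sum_{j\le k}w_j$ and $U_k=[u_k]_k$. Set $u_k$, $w_k$, $U_k$ and $\varepsilon_k$ equal to zero for $k<0$. We have $\tau(U_k)\le4\|x\|_1$ and
\[
\pi(\mu_k)x=[x^{1/2}]_k\le2U_k+2[v_k]_k .
\]
By \eqref{dist} and \eqref{eps}, it suffices to find $A_0=A_0(B,q)$ such that
\begin{equation}\label{goal}
\sum_kd(U_k;A_0\lambda)\le(1-q^{1/2})^{-4}\sum_k\varepsilon_k .
\end{equation}
For suitable $m\ge1$ we shall use the splitting
\begin{equation}\label{split}
u_k=u_{k-m}+\sum_{i=0}^{m-1}w_{k-i}.
\end{equation}

\emph{Step 2: a uniform $L_2$ bound when $\kappa=1$.} In this case $\tau(U_k)\le4\lambda$ and $\varepsilon_k\le1$. Fix $m$ with $Bq^m\le1/4$, and let $N_k=\|U_k\|_2^{1/2}$. By \eqref{split}, \eqref{transport} and (b),
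\[
N_k\le\big(4B\lambda+Bq^mN_{k-m}^2\big)^{1/2}+m(B\lambda)^{1/2}\le\tfrac12N_{k-m}+(m+2)(B\lambda)^{1/2}.
\]
By induction, $\|U_k\|_2\le C_1\lambda$ for all $k$, where $C_1=4(m+2)^2B$.

\emph{Step 3: the level sets.} In both cases put $A_0=4B(4+C_1)$. Fix $k$, and let $e=\chi_{(A_0\lambda,\infty)}(U_k)$ and $t=\tau(e)<\infty$. We may assume $t>0$. Now choose a new value of $m$. If $\kappa=0$, take $m=k+1$. If $\kappa=1$, let $m\ge1$ be the least integer with $q^m\le t^{1/2}$; then $t^{1/2}\le q^i$ for $0\le i<m$.

The old part $u_{k-m}$ vanishes if $\kappa=0$. If $\kappa=1$, then \eqref{transport}, \eqref{mix} and Step 2 give
\[
\tau\big(e[u_{k-m}]_k\big)\le4B\lambda t+Bq^mt^{1/2}C_1\lambda\le\tfrac14A_0\lambda t .
\]
For the recent parts, $0\le i<m$, we obtain from \eqref{transport}, \eqref{mix} and \eqref{eps}
\[
\tau\big(e[w_{k-i}]_k\big)\le B\kappa\lambda\, t\varepsilon_{k-i}+Bq^i\lambda(t\varepsilon_{k-i})^{1/2}\le2B\lambda q^i(t\varepsilon_{k-i})^{1/2}.
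\]
The last step uses $t^{1/2}\le q^i$ and $\varepsilon_{k-i}\le1$ when $\kappa=1$. Since $\tau(eU_k)\ge A_0\lambda t$, the triangle inequality applied to \eqref{split} yields
\[
(A_0\lambda t)^{1/2}\le\tfrac12(A_0\lambda t)^{1/2}+(2B\lambda)^{1/2}\sum_{i\ge0}q^{i/2}(t\varepsilon_{k-i})^{1/4}.
\]
As $A_0\ge8B$, this implies $t^{1/4}\le\sum_iq^{i/2}\varepsilon_{k-i}^{1/4}$. By H\"older's inequality,
\[
t\le(1-q^{1/2})^{-3}\sum_{i\ge0}q^{i/2}\varepsilon_{k-i}.
\]
Summing over $k$ proves \eqref{goal}.
\end{proof}

\section{Ergodic theorem for semisimple Lie groups}\label{secball}
In this section and the next, $G$ is a connected semisimple Lie group with finite center and no compact factors. Constants $C,c>0$ may depend on $G$ and on the constants in the spectral gap, and may change from line to line.

\subsection{Structure theory}
Fix an Iwasawa decomposition $G=KAN$. Let $\mathfrak a$ be the Lie algebra of $A$, let $r=\dim\mathfrak a$, and let $\mathfrak a^+$ be the closed positive chamber. Let $\Sigma^+$ be the set of positive roots, with multiplicities $m_\alpha$, and put $\rho=\frac12\sum m_\alpha\alpha$. We identify $\mathfrak a$ with its dual through the Killing form. Then $\hat\rho=\rho/|\rho|$ lies in the interior of $\mathfrak a^+$.

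Each $g\in G$ lies in $Ke^{H(g)}K$ for a unique $H(g)\in\mathfrak a^+$. The number $|g|=|H(g)|$ is the distance from $gK$ to $K$ in $G/K$. It is symmetric and subadditive, and by \cite[Lemma 2.3]{Ka}
\begin{equation}\label{lip}
|H(g_1gg_2)-H(g)|\le|g_1|+|g_2| .
\end{equation}
Let $m_K$ be the Haar probability measure on $K$, and put $\sigma_H=m_K*\delta_{e^H}*m_K$. Haar measure on $G$ is $\int_{\mathfrak a^+}\sigma_H\,\xi(H)\,dH$, where
\[
\xi(H)=\prod_{\alpha\in\Sigma^+}(\sinh\alpha(H))^{m_\alpha}\le e^{2\rho(H)}.
\]

\subsection{Ball averages}
Let $B_t=\{g:|g|\le t\}$, let $V(t)$ be its Haar measure, and let $\beta_t$ be the uniform probability measure on $B_t$. For $t\ge1$ one has $V(t)\asymp t^{(r-1)/2}e^{2|\rho|t}$ \cite{Str,Kn}. The Bishop--Gromov inequality gives $V'(t)\le CV(t)$. Therefore
\begin{equation}\label{regular}
\beta_t\le C\beta_{t+s},\qquad\|\beta_{t+s}-\beta_t\|\le Cs\qquad(t\ge1,\ 0\le s\le1).
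\end{equation}
Write $\beta_t=\int_{\mathfrak a^+}\sigma_H\,\omega_t(H)\,dH$. For $H\in\mathfrak a^+$ with $|H|\le t$, put $H=u\hat\rho+y$ with $y\perp\rho$, and let $\Delta=t-u$. Then $0\le u\le t$ and
\begin{equation}\label{radial}
\omega_t(H)\le Ct^{-(r-1)/2}e^{-2|\rho|\Delta},\qquad|y|^2\le2t\Delta .
\end{equation}
In particular, for each $\varepsilon>0$ the $\omega_t$-mass of $\{\Delta>\varepsilon t\}$ decays exponentially in $t$.

\subsection{Spectral gap}
\begin{defn}\label{gapdef}
The system $(\M,\tau,G,\pi)$ has a \emph{spectral gap} if, for $E$ as in Section~\ref{secdisp} and some $C,\theta>0$,
\[
\|\pi(\sigma_H)-E\|_{2\to2}\le C\exp\big(-\theta\min_{\alpha\in\Sigma^+}\alpha(H)\big)\qquad(H\in\mathfrak a^+).
\]
\end{defn}

If $G$ is simple with property (T), there are $C,\theta>0$ such that $\|\varrho(\sigma_H)\|\le Ce^{-\theta\rho(H)}$ for every unitary representation $\varrho$ without nonzero invariant vectors \cite{Co,CHH}. If $G$ is semisimple with property (T), a representation without nonzero invariant vectors splits into finitely many pieces, on each of which some simple factor has no nonzero invariant vector. Since $\sigma_H$ is the convolution of the corresponding measures on the factors, every ergodic action of $G$ with $\tau(1)=1$ has a spectral gap.

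For any $G$ and any semifinite $\mathcal N$, the action by right translation on $L_\infty(G)\bar\otimes\mathcal N$ has a spectral gap with $E=0$. Indeed, the norm in question is Harish-Chandra's function $\Xi(e^H)$, which is $O(e^{-\rho(H)/2})$.

Assume from now on that $\pi$ has a spectral gap. For small $\varepsilon$, the condition $\Delta\le\varepsilon t$ implies $\min_\alpha\alpha(H)\ge ct$, by \eqref{radial}. Hence $\|\pi(\beta_t)-E\|_{2\to2}\le Ce^{-ct}$. So for $x\in L_1(\M)\cap\M$, the averages with radii $\sqrt n$ converge a.u.\ to $Ex$. By \eqref{regular} it follows that
\begin{equation}\label{dense}
\pi(\beta_t)x\to Ex\quad\text{a.u.\ as }t\to\infty,\qquad x\in L_1(\M)\cap\M .
\end{equation}

\subsection{A random walk on the Iwasawa subgroup}
We construct a walk that moves at exactly constant speed in the direction $\rho$ and diffuses in the orthogonal directions. Let $Z_1,\dots,Z_{r-1}$ be an orthonormal basis of $\rho^\perp$. For $L\ge1$ put $a=(8L/|\rho|)^{1/2}$, and consider the random vector
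\[
\zeta=L\hat\rho+a\sum_{i=1}^{r-1}\pm Z_i
\]
with independent fair signs. Fix $L$ so large that $\alpha(\zeta)\ge1$ for all $\alpha\in\Sigma^+$ and all choices of signs.

Let $\zeta_1,\zeta_2,\dots$ be independent copies of $\zeta$, and let $S_k=\zeta_1+\dots+\zeta_k$, with $S_0=0$. Let $n_1,n_2,\dots$ be independent of these and of each other, and uniform on a fixed compact neighbourhood of the identity in $N$. Put $s_j=e^{\zeta_j}n_j$ and $g_k=s_k\cdots s_1$, with $g_0$ the identity. Then
\[
g_k=e^{S_k}n^{(k)},\qquad n^{(k)}=(e^{-S_{k-1}}n_ke^{S_{k-1}})\cdots(e^{-S_1}n_2e^{S_1})\,n_1 .
\]
The map $\mathrm{Ad}(e^{-S_j})$ has norm at most $e^{-j}$ on the Lie algebra of $N$, and $|\exp X|\le C\|X\|$. So there is $R_1$ with $|n^{(k)}|\le R_1$ for all $k$.

Put $R_0=L+a\sqrt r$ and $R=1+R_0+R_1$. Let $h,h_0,h_1,\dots$ be further independent random elements with law $\beta_R$. Define
\[
\gamma_k=h_kg_kh,\qquad\mathcal F_k=\sigma(h,h_0,\dots,h_k,s_1,\dots,s_k),
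\]
and let $\mu_k=\EE(\beta_R*\delta_{g_k}*\beta_R)$ be the law of $\gamma_k$. The element $h_k$ blurs the position at time $k$ but does not affect later positions.

\begin{lem}\label{walkdisp}
The sequence $(\mu_k)$ is dispersive for $\pi$.
\end{lem}
\begin{proof}
We have $\gamma_{k+m}\gamma_k^{-1}=h_{k+m}(s_{k+m}\cdots s_{k+1})h_k^{-1}$. Its conditional density given $\mathcal F_k$ is therefore
\[
g\mapsto V(R)^{-1}\PP(g_m\in B_Rgb),
\]
evaluated at $b=h_k\in B_R$. Fix $g$ and $b$, and condition on $\zeta_1,\dots,\zeta_m$ and $n_2,\dots,n_m$. Then $g_m=e^{S_m}n'n_1$ with $n'\in N$ fixed.

If two values $n_1,\tilde n_1$ both put $g_m$ in $B_Rgb$, then the conjugate of $n_1\tilde n_1^{-1}$ by $e^{S_m}n'$ lies in the compact set $B_{2R}\cap N$. This conjugation multiplies Haar measure on $N$ by $e^{2\rho(S_m)}$. So the conditional probability is at most $Ce^{-2\rho(S_m)}$. By \eqref{lip} it vanishes unless $|H(g)-S_m|\le R_2$, where $R_2=2R+R_1$. Thus (a) of Definition~\ref{disp} holds with
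\[
d\eta_m(g)=C\,\EE\big(e^{-2\rho(S_m)}\mathbf 1_{\{|H(g)-S_m|\le R_2\}}\big)\,dg .
\]
Since $\xi(H)\le e^{2\rho(H)}$, we can write $\eta_m=\int_{\mathfrak a^+}\sigma_H\,\varphi_m(H)\,dH$ with
\[
0\le\varphi_m(H)\le C\,\PP(|H-S_m|\le R_2).
\]
So the masses $\|\eta_m\|$ are bounded. On the support of $\varphi_m$ we have $\min_\alpha\alpha(H)\ge m-C$. Hence (b) follows from the spectral gap, with $q=e^{-\theta}$.
\end{proof}

\begin{lem}\label{dominate}
There are positive measures $\nu_k$ with $\sum_k\|\nu_k\|<\infty$ such that, for $t\ge1$ and $k=\lceil(t+2)/L\rceil$,
\[
\beta_t\le C\sum_{j=1}^ke^{-|\rho|L(k-j)}\mu_j+\nu_k .
\]
\end{lem}
\begin{proof}
Put $T=kL$. On $B_t$, the density of $\beta_1*\beta_T*\beta_1$ equals $1/V(T)$, and $V(T)\le CV(t)$. Therefore
\begin{equation}\label{smooth}
\beta_t\le C\int_{\mathfrak a^+}\beta_1*\delta_{e^H}*\beta_1\;\omega_T(H)\,dH .
\end{equation}
We use \eqref{radial} with $T$ in place of $t$. Fix $0<\varepsilon<1/2$ with $(2\varepsilon)^{1/2}L\le a/2$. Let $\nu_k$ be the contribution of the region $\Delta>\varepsilon T$ to the right side of \eqref{smooth}. Its mass decays exponentially in $k$.

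In the remaining region put $j=\lceil u/L\rceil$. Then $k/2\le j\le k$, $\Delta\ge(k-j)L$ and $|y|\le aj$. Write $y=\sum y_iZ_i$, and choose integers $z_i\equiv j\pmod2$ with $|z_i|\le j$ and $|z_i-y_i/a|\le1$. The point $jL\hat\rho+a\sum z_iZ_i$ is within $R_0$ of $H$. By Stirling's formula, a sum of $j$ fair signs equals $z_i$ with probability at least $cj^{-1/2}e^{-z_i^2/j}$. Since $z_i^2\le2y_i^2/a^2+2$,
\[
\PP(|S_j-H|\le R_0)\ge ck^{-(r-1)/2}e^{-4|y|^2/(a^2k)}\ge ck^{-(r-1)/2}e^{-|\rho|\Delta}.
\]
The last step uses $|y|^2\le2kL\Delta$ and $a^2=8L/|\rho|$. Comparing with \eqref{radial}, we find that in this region
\begin{equation}\label{compare}
\omega_T(H)\le C\sum_{j=1}^ke^{-|\rho|L(k-j)}\,\PP(|S_j-H|\le R_0).
\end{equation}

If $|S_j-H|\le R_0$, write $e^H=e^{H-S_j}\,g_j\,(n^{(j)})^{-1}$. By the choice of $R$, this gives
\[
\beta_1*\delta_{e^H}*\beta_1\le C\,\beta_R*\delta_{g_j}*\beta_R .
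\]
Integrate over the ball of such $H$ and take expectations. We obtain
\[
\int\PP(|S_j-H|\le R_0)\;\beta_1*\delta_{e^H}*\beta_1\,dH\le C\mu_j .
\]
Together with \eqref{smooth} and \eqref{compare}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
By linearity we may assume $x\ge0$. In (iv) this is legitimate because the positive and negative parts of $\operatorname{Re}x$ and $\operatorname{Im}x$ satisfy the same integrability condition as $x$.

(i) Let $A$ be given by Theorem~\ref{count} and Lemma~\ref{walkdisp}. Put $b=|\rho|L$ and $y_k=\sum_{j\le k}e^{-b(k-j)}\pi(\mu_j)x$. For $\lambda>\kappa\|x\|_1$, inequality \eqref{dist} and Theorem~\ref{count} give
\[
\sum_kd\Big(y_k;\frac{A\lambda}{1-e^{-b/2}}\Big)\le\sum_{i\ge0}\sum_jd\big(\pi(\mu_j)x;Ae^{bi/2}\lambda\big)\le\frac{A}{1-e^{-b/2}}\,\frac{\|x\|_1}{\lambda}.
\]
Also $\sum_kd(\pi(\nu_k)x;\lambda)\le\sum_k\|\nu_k\|\,\|x\|_1/\lambda$. In Lemma~\ref{dominate}, each $k$ arises from at most $L+1$ integer values of $t$. So (i) follows from \eqref{dist} after rescaling $\lambda$.

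(ii) If $\lambda> C\|Ex\|_\infty$, let $e=\bigwedge_n\chi_{[0,\lambda]}(\pi(\beta_n)x)$. Then $\tau(e^\perp)\le C\|x\|_1/\lambda$ by (i). By \eqref{regular}, $e(\pi(\beta_t)x)e\le C\lambda$ for all $t\ge1$. Smaller $\lambda$ occur only when $\tau(1)=1$, and then $e=0$ will do. This is the weak type inequality. Convergence follows from \eqref{dense} and Lemma~\ref{banach}.

(iii) The integers $\lceil t_n\rceil$ are distinct, and $\beta_{t_n}\le C\beta_{\lceil t_n\rceil}$. Since $d$ is monotone, (i) holds with $\beta_{t_n}$ in place of $\beta_n$ and a larger constant. Apply this to $x^{(l)}$. By \eqref{meet} we obtain the one-sided bound required in Lemma~\ref{banach}.

(iv) For $s>0$ we have $x\le s/2+x^{(s/2)}$. So (i) gives
\[
\sum_nd(\pi(\beta_n)x;s)\le C\tau(x^{(s/2)})/s\qquad\text{for }s> C\|Ex\|_\infty.
\]
Integrating over $s>\lambda$, we get for $\lambda> C\|Ex\|_\infty$
\[
\sum_n\tau\big((\pi(\beta_n)x-\lambda)_+\big)\le C\,\tau\big(x\log^+(2x/\lambda)\big).
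\]
On each interval $[n,n+1]$, the family $F_t=V(t)V(n+1)^{-1}\pi(\beta_t)x$ increases to $\pi(\beta_{n+1})x$. Apply Lemma~\ref{mono} on each interval, and let $e$ be the meet of the resulting projections. Since $V(n+1)\le CV(t)$,
\[
\tau(e^\perp)\le\frac C\lambda\,\tau\big(x\log^+(2x/\lambda)\big),\qquad\sup_{t\ge1}\|(\pi(\beta_t)x)e\|_\infty\le C\lambda .
\]
Now replace $x$ by $x^{(l)}$. For fixed $\lambda$, the restriction on $\lambda$ holds for large $l$, and the bound on $\tau(e^\perp)$ tends to zero as $l\to\infty$. Lemma~\ref{banach} and \eqref{dense} complete the proof. \qed

\begin{proof}[Proof of Corollary~\ref{corC}]
Theorem~\ref{thmB}(iii) shows that (a) implies (b), and (b) clearly implies (c). If (a) fails, Theorem~\ref{thmA}(ii) with $\mu_n=\beta_n$ and $\Phi(t)=t^p$ shows that (c) fails.
\end{proof}

\section{Real radii on the symmetric space}\label{secreal}

\begin{prop}\label{example}
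There are a semifinite von Neumann algebra $\mathcal N$ and a positive $f\in L_1(G/K;L_1(\mathcal N))$ such that, for the action by right translation on $L_\infty(G)\bar\otimes\mathcal N$, the averages $\pi(\beta_t)f$ do not converge a.u.\ as $t\to\infty$.
\end{prop}
\begin{proof}
Here $\pi(\beta_t)f(\omega)$ is the mean of $f$ over the ball of radius $t$ about $\omega\in G/K$. Fix $J\in\{4,4^2,\dots\}$ and put $Z=V(2J)$. For $J\le l<2J$, let $n_l$ be the power of two with $Z/2<n_lV(l)\le Z$, and let $n=n_J$. Take an orthonormal basis consisting of $\phi_0$ and vectors $\phi_{l,i}$ with $1\le i\le n_l$. Put
\[
v_s=\phi_0+J^{-1/2}\sum_l\phi_{l,\lceil sn_l/n\rceil}\qquad(1\le s\le n),
\]
so that $\|v_s\|^2=2$.

Let $\ell$ be a unit speed geodesic starting at the origin $o$. Let $\Omega_l$ be the set of points at distance between $l$ and $l+1$ from $o$ that make an angle of at least $\pi/2$ with $\ell$ at $o$. Translating by $\hat\rho$ in the formula for Haar measure gives $V(l+1)\ge e^{2|\rho|}V(l)$. By the geodesic symmetry at $o$, the set $\Omega_l$ therefore has measure at least $cV(l)$. By nonpositive curvature, the distance from any $\omega\in\Omega_l$ is strictly increasing along $\ell$.

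Let $\psi_s$ be the normalized indicator of a small ball about $\ell(s/n)$, and put
\[
f_J=\frac Yn\sum_{s=1}^n\psi_s\,v_sv_s^*,
\]
with $Y$ chosen below. By compactness, the balls can be taken so small that for every $l$, every $\omega\in\Omega_l$ and every $0\le s\le n$ there is a rational $t\in[l,l+3]$ with
\[
V(t)\,\pi(\beta_t)f_J(\omega)=\frac Yn\sum_{s'\le s}v_{s'}v_{s'}^* .
\]

Suppose that $\omega\in\Omega_l$ and that a projection $e$ satisfies $\|\pi(\beta_t)f_J(\omega)e\|\le1$ for all rational $t\ge J$. Let $w_i$ be the mean of the $v_s$ with $\lceil sn_l/n\rceil=i$. Subtract two of the sums above and multiply on the left by $\phi_0^*$. This gives
\[
\|ew_i\|\le2V(l+3)n_l/Y\le C_0Z/Y,
\]
where $C_0$ depends only on $G$. Take $Y=2C_0Z\sqrt J$, so that $\|ew_i\|^2\le1/(4J)$.

The component of $w_i$ in the span of $\phi_{l,1},\dots,\phi_{l,n_l}$ is $J^{-1/2}\phi_{l,i}$. Hence $\sum_iw_iw_i^*$ has $n_l$ eigenvalues that are at least $1/J$. It follows that
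\[
\frac{n_l-\mathrm{Tr}(e^\perp)}{J}\le\sum_i\|ew_i\|^2\le\frac{n_l}{4J},
\]
that is, $\mathrm{Tr}(e^\perp)\ge3n_l/4$.

Give this matrix algebra the trace $(JZ)^{-1}\mathrm{Tr}$. Then $\|f_J\|_1=4C_0J^{-1/2}$. Integrating the last bound over the sets $\Omega_l$, we see that every projection-valued function $e$ on $G$ with $\sup_{t\ge J}\|(\pi(\beta_t)f_J)e\|_\infty\le1$ has $\tau(e^\perp)\ge c_0$, where $c_0>0$ does not depend on $J$.

Let $\mathcal N$ be the direct sum of these matrix algebras, and let $f=\bigoplus_Jf_J$, which is integrable. By Theorem~\ref{thmB}(iii), the only possible a.u.\ limit of $\pi(\beta_t)f$ is $0$. The bound just proved rules it out.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} C. Anantharaman-Delaroche, \emph{On ergodic theorems for free group actions on noncommutative spaces}, Probab. Theory Related Fields 135 (2006).
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
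\bibitem{BV} B. Bekka and A. Valette, \emph{Kazhdan's property (T) and amenable representations}, Math. Z. 212 (1993).
\bibitem{BB} L. Bowen and P. Burton, \emph{Failure of the $L^1$ pointwise ergodic theorem for $\mathrm{PSL}_2(\mathbb R)$}, arXiv:1901.01299.
\bibitem{BN} L. Bowen and A. Nevo, \emph{Hyperbolic geometry and pointwise ergodic theorems}, arXiv:1509.09218.
\bibitem{Bu} A. Bufetov, \emph{Convergence of spherical averages for actions of free groups}, Ann. of Math. 155 (2002).
\bibitem{CW} L. Cadilhac and S. Wang, \emph{Noncommutative maximal ergodic inequalities for amenable groups}, arXiv:2206.12228.
\bibitem{CO} R. Chacon and D. Ornstein, \emph{A general ergodic theorem}, Illinois J. Math. 4 (1960).
\bibitem{CoW} A. Connes and B. Weiss, \emph{Property T and asymptotically invariant sequences}, Israel J. Math. 37 (1980).
\bibitem{Co} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979.
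\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{Cu} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. 1 (1971).
\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. 123 (1986).
\bibitem{GMR} H. Ghorui, S. Mondal and S. K. Ray, \emph{Failure of noncommutative Rota's theorem with $L(\log L)^\alpha$ endpoint}, arXiv:2610.31560.
\bibitem{HLW} G. Hong, B. Liao and S. Wang, \emph{Noncommutative maximal ergodic inequalities associated with doubling conditions}, Duke Math. J. 170 (2021).
\bibitem{HR} G. Hong and S. K. Ray, \emph{Noncommutative ergodic theorems for action of semisimple Lie groups}, arXiv:2508.07444.
\bibitem{HRi} G. Hong and \'E. Ricard, \emph{Failure of almost uniform convergence for noncommutative martingales}, Probab. Theory Related Fields (2024).
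\bibitem{Hu} Y. Hu, \emph{Maximal ergodic theorems for some group actions}, J. Funct. Anal. 254 (2008).
\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. 20 (2007).
\bibitem{Ka} F. Kassel, \emph{Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory 18 (2008).
\bibitem{Kn} G. Knieper, \emph{On the asymptotic geometry of nonpositively curved manifolds}, Geom. Funct. Anal. 7 (1997).
\bibitem{La} E. C. Lance, \emph{Ergodic theorems for convex sets and operator algebras}, Invent. Math. 37 (1976).
\bibitem{Lin} E. Lindenstrauss, \emph{Pointwise theorems for amenable groups}, Invent. Math. 146 (2001).
\bibitem{MNS} G. Margulis, A. Nevo and E. M. Stein, \emph{Analogs of Wiener's ergodic theorems for semisimple Lie groups II}, Duke Math. J. 103 (2000).
\bibitem{NT} A. Naor and T. Tao, \emph{Random martingales and localization of maximal inequalities}, J. Funct. Anal. 259 (2010).
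\bibitem{Ne} A. Nevo, \emph{Pointwise ergodic theorems for radial averages on simple Lie groups I}, Duke Math. J. 76 (1994).
\bibitem{NS} A. Nevo and E. M. Stein, \emph{Analogs of Wiener's ergodic theorems for semisimple groups I}, Ann. of Math. 145 (1997).
\bibitem{Str} J.-O. Str\"omberg, \emph{Weak type $L^1$ estimates for maximal functions on non-compact symmetric spaces}, Ann. of Math. 114 (1981).
\bibitem{Tao} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015).
\bibitem{Ye} F. J. Yeadon, \emph{Ergodic theorems for semifinite von Neumann algebras I}, J. London Math. Soc. 16 (1977).
\end{thebibliography}
\end{document}
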